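\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Slicing carpets in every irrational direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar self-similar sets of dimension $s>1$ generated by maps $x\mapsto(x+d_i)/m_i$ with integer data. If three of the $m_i$ are multiplicatively independent, we prove that Marstrand's theorems hold in every irrational direction: the projection has positive length and almost every non-empty slice has dimension $s-1$. If four are independent and the open set condition holds, the natural measure has $L^2$ projections outside a closed set of rational slopes. In the second result four cannot be replaced by three.
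\end{abstract}

\maketitle

\section{Introduction and Statements}\label{sintro}

Let $\Lambda\subset\R^2$ be a \emph{lattice carpet}, by which we mean the attractor of a finite iterated function system
\[
\Phi=\Big\{F_i(x)=\frac{x+d_i}{m_i}\Big\}_{i\in\mathcal I},\qquad m_i\in\{2,3,\dots\},\quad d_i\in\Z^2.
\]
The pieces may have different sizes and may overlap. The \emph{rank} of $\Phi$ is the rank of the multiplicative group generated by the $m_i$. Thus the Sierpi\'nski carpet and the right-angle Sierpi\'nski gasket have rank one, while a carpet made of squares of sides $\frac13,\frac15,\frac17$ has rank three. Write $s=\dim_H\Lambda$, which is also the box dimension of $\Lambda$ \cite{Fa}. We assume throughout that $s>1$. When the open set condition holds, $\nu$ stands for the natural measure, that is, the self-similar measure with weights $m_i^{-s}$.

For a slope $\theta\in\R$ put $\proj_\theta(x,y)=y-\theta x$. Let $\Lambda_\theta$ and $\nu_\theta$ be the images of $\Lambda$ and $\nu$ under $\proj_\theta$, and let $E_{\theta,a}=\Lambda\cap\proj_\theta^{-1}(a)$. We call $\theta$ \emph{exceptional} unless $\Lambda_\theta$ has positive Lebesgue measure and
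\[
\dim_HE_{\theta,a}=\dim_BE_{\theta,a}=s-1\quad\text{for Lebesgue almost every }a\in\Lambda_\theta.
\]
The value $s-1$ comes from the following theorem \cite{Ma}.

\begin{prop}[Marstrand]
Let $E\subset\R^2$ be a Borel set with $0<\mathcal H^s(E)<\infty$, where $s>1$. For almost every $\theta$, the set of $a$ with $\dim_H(E\cap\proj_\theta^{-1}(a))=s-1$ has positive Lebesgue measure.
\end{prop}

This gives no information about a prescribed slope, and rational slopes can be exceptional. Manning and Simon \cite{MS} proved this for the Sierpi\'nski carpet. For the gasket, B\'ar\'any, Ferguson and Simon \cite{BFS} showed that at rational slopes the Lebesgue-typical slice has dimension below $s-1$, whereas the $\nu_\theta$-typical slice has dimension above $s-1$. B\'ar\'any and Rams \cite{BR} treated a large class of carpets in a single base.

It is natural to ask whether rationality is the only obstruction. For the dimension of $\Lambda_\theta$ it is, by the work of Hochman \cite{Ho}; see \cite{OA,KK1} for the recent proof of the exact overlaps conjecture. For carpets in a single base, Shmerkin \cite{Sh} bounded the dimension of every slice of irrational slope from above by $s-1$. On the other hand, the general results on positive length of $\Lambda_\theta$ and absolute continuity of $\nu_\theta$, due to Shmerkin and Solomyak \cite{SS} and K\"aenm\"aki and Orponen \cite{KO}, exclude an unspecified set of slopes of Hausdorff dimension zero. Such a set can be uncountable. Simon and V\'ag\'o \cite{SV} proved that for the Sierpi\'nski carpet $\nu_\theta$ is singular for a residual set of $\theta$. The results for all directions in \cite{Ra,JS1,JS2,ARW} concern systems in which magnification moves the direction of projection, and for homotheties it never moves.

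Our first theorem answers the question for all lattice carpets of rank at least three. It needs no separation condition, and no Diophantine condition on the slope.

\begin{theorem}\label{tset}
If $\Phi$ has rank at least three, then no irrational slope is exceptional. Moreover, the closure of $\{\theta:\Lambda_\theta\text{ is Lebesgue null}\}$ is contained in $\Q$.
\end{theorem}

With one more independent ratio we can treat the natural measure itself.

\begin{theorem}\label{tmeasure}
Suppose that $\Phi$ has rank at least four and satisfies the open set condition. Then there is a closed set $\mathcal E\subset\R$, contained in $\Q$, such that for every $\theta\notin\mathcal E$
\begin{enumerate}
\item $\nu_\theta$ has a density in $L^2(\R)$, whose norm is locally bounded in $\theta$;
\item $\theta$ is not exceptional.
\end{enumerate}
\end{theorem}

So in rank four the phenomenon found in \cite{MS,BFS,BR} disappears for most rational slopes.

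\begin{cor}
In the setting of Theorem \ref{tmeasure}, consider the fractions $\theta$ with denominator at most $Q$ in a fixed bounded interval. For a proportion of them tending to one as $Q\to\infty$, both the Lebesgue-typical and the $\nu_\theta$-typical slice have dimension $s-1$.
\end{cor}

\begin{proof}
The Farey fractions equidistribute, and $\mathcal E$ is closed and null.
\end{proof}

The rank in Theorem \ref{tmeasure} is optimal.

\begin{theorem}\label{tsharp}
There is a lattice carpet of rank three, with $s>1$ and the open set condition, such that $\nu_\theta$ is singular for uncountably many $\theta$ and $\Lambda_0$ is Lebesgue null.
\end{theorem}

Our method does not reach ranks one and two, so it says nothing new about the gasket itself. We also do not prove that $\Lambda_\theta$ contains an interval.

Theorems \ref{tset} and \ref{tmeasure} follow from one statement about expansions in a random sequence of bases. Such disintegrations of self-similar measures go back to \cite{GSSY,SSS}. Let $\cB$ be a finite set of integers greater than one, and let $\mathcal P$ be the set of primes dividing some member of $\cB$. For $b\in\cB$ let $D_b\subset\R^2$ be a finite non-empty set of digits. We assume that the group $\Gamma$ generated by all the sets $D_b-D_b$ is contained in $\Z^2$. We also assume that for each $b_1,\dots,b_n\in\cB$ the sums $\sum_{k\le n}d_k/(b_1\cdots b_k)$, $d_k\in D_{b_k}$, are distinct. A base $b$ is \emph{full} if it is divisible by every prime in $\mathcal P$ and $D_b-D_b$ generates $\Gamma$.

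Fix $\eta\in(0,1)$. A random sequence $\omega=(b_1,b_2,\dots)$ in $\cB$, with natural filtration $(\cF_k)$, is \emph{admissible} if for all $k\ge0$ and all integers $g$, almost surely,
\begin{align}
&\E\big[b_{k+1}(\sharp D_{b_{k+1}})^{\eta-1}\mid\cF_k\big]\le e^{-\eta},\tag{A1}\label{a1}\\
&\PP(b_{k+1}\text{ is full}\mid\cF_k)\ge\eta,\tag{A2}\label{a2}\\
&\sum_{n\ge1}n^{3/2}\,\PP(b_{k+1}\cdots b_{k+n}=g\mid\cF_k)\le\eta^{-1}.\tag{A3}\label{a3}
\end{align}
Conditionally on $\cF_k$, the sequence $(b_{k+1},b_{k+2},\dots)$ is again admissible. Let $\mu_\omega$ be the law of $\sum_{k\ge1}d_k/(b_1\cdots b_k)$, where the $d_k$ are independent and uniform on $D_{b_k}$, and let $\mu=\E\mu_\omega$.

\begin{theorem}\label{tmodel}
Every irrational $\theta_0$ has a neighbourhood on which $\proj_\theta\mu$ has a density of bounded $L^2$ norm. The neighbourhood and the bound are the same for all admissible sequences.
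\end{theorem}

We shall see that one may take $\Gamma=\Z^2$. The Fourier transform of $\mu_\omega$ is
\[
\widehat\mu_\omega(v)=\prod_{k\ge1}\phi_{b_k}(v_k),\qquad v_k=\frac{v}{b_1\cdots b_k},\qquad\phi_b(v)=\frac1{\sharp D_b}\sum_{d\in D_b}e^{2\pi i\langle v,d\rangle}.
\]
Define $N_k\in\Z^2$ by $v_k-N_k\in[-\frac12,\frac12)^2$. We call the step $k\ge1$ \emph{active} if $N_{k-1}\ne b_kN_k$, and write $\cA=\cA(v,\omega)$ for the finite set of active steps. The \emph{gaps} of a set $S=\{\sigma_1<\dots<\sigma_r\}$ of positive integers are the numbers $t_i=\sigma_i-\sigma_{i-1}$, where $\sigma_0=0$. Put
\[
\|S\|=\sum_{i=1}^r(1+\log t_i),\qquad\Psi_{c,T}(S)=e^{cr}\prod_{i:\,t_i\ge T}t_i^{6/5}.
\]
The following two propositions concern, respectively, one frequency and a whole line of frequencies. Both hold uniformly over admissible sequences.

\begin{prop}\label{pgap}
Let $\Gamma=\Z^2$. There is $c>0$ such that for all large $T$ and all $v\in\R^2$,
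\[
\E\big[\,|\widehat\mu_\omega(v)|^{2\eta}\,\Psi_{c,T}(\cA(v,\omega))\big]\le1.
\]
\end{prop}

\begin{prop}\label{plocal}
Let $\Gamma=\Z^2$, let $\theta_0$ be irrational and let $\eps>0$. There are $C<\infty$ and a neighbourhood of $\theta_0$ such that for every $\theta$ in it and every finite $S\subset\{1,2,\dots\}$,
\[
\E\int_\R|\widehat\mu_\omega(v)|^{2-2\eta}\,\mathbf 1\{\cA(v,\omega)\subset S\}\,d\xi\le Ce^{\eps\|S\|},\qquad v=(-\theta\xi,\xi).
\]
\end{prop}

For $S=\{1,\dots,n\}$, Proposition \ref{plocal} is an estimate of the kind given by Shmerkin's theorem on $L^q$ dimensions \cite{Sh}, with the usual loss $e^{\eps n}$. What is new is that an inactive stretch of length $t$ adds only $\eps\log t$ to the exponent. This makes it possible to sum over all $S$ against the polynomial gain in Proposition \ref{pgap}. That gain comes from \eqref{a3}. It is the mechanism behind weak disorder for directed polymers in three transverse dimensions \cite{Bo}, and it explains the rank four. In rank three we obtain \eqref{a3} from the unpredictable paths of Benjamini, Pemantle and Peres \cite{BPP}.

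Propositions \ref{pgap} and \ref{plocal} are proved in Sections \ref{sgap} and \ref{slocal}. From them we deduce Theorems \ref{tmodel}, \ref{tset} and \ref{tmeasure} in Section \ref{smain}. The example for Theorem \ref{tsharp} is built in Section \ref{ssharp}.

\section{Proof of Proposition \ref{pgap}}\label{sgap}

A run of inactive steps ends when $N_{k-1}$ is not divisible by the next base. After a long run it is unlikely that all the prime powers in $N_{k-1}$ have been used up together. We show that a large unused power forces active steps at many scales afterwards.

From now on $B=\max\cB$ and $|\cdot|$ is the maximum norm. The letters $C,c$ denote positive constants depending only on the digit sets, on $\eta$ and, later, on $\theta_0$. An interval is a set $I=(k,l]=\{k+1,\dots,l\}$. Put
\[
b_I=b_{k+1}\cdots b_l,\qquad V_I=N_k-b_IN_l=b_I(v_l-N_l)-(v_k-N_k).
\]
Then $V_I=0$ if $I$ contains no active step. If $J$ is an interval immediately to the left of $I$, then
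\begin{equation}\label{eV}
|V_I|\le b_I,\qquad V_{J\cup I}=V_J+b_JV_I.
\end{equation}
Note that $k$ is active if and only if $b_k$ does not divide $N_{k-1}$.

Fix $v$, and let $\sigma_1<\dots<\sigma_r$ be the active steps and $t_i$ their gaps. The $\sigma_i$ are stopping times, $r$ is bounded in terms of $v$, and there is an active step after $\sigma_{i-1}$ exactly when $N_{\sigma_{i-1}}\ne0$. Write $\ord_p(N)$ for the exponent of the largest power of $p$ dividing both coordinates of $N$, and put
\[
e_i=\max_{p\in\mathcal P}\ord_p(N_{\sigma_i-1}),\qquad\rho_i=\min\{t_i,1+e_i\},\qquad\beta=\sharp\mathcal P+2.
\]
Call $(\sigma_{i-1},\sigma_i]$ \emph{lean} if fewer than $\eta t_i/2$ of its bases are full. Let $t_i^*=t_i$ in that case and $t_i^*=0$ otherwise.

\begin{lemma}\label{lmoment}
On the event $\{r\ge i\}$,
\[
\E\big[t_i^{3/2}\rho_i^{-\beta}\mid\cF_{\sigma_{i-1}}\big]\le C\quad\text{and}\quad\E\big[e^{ct_i^*}\mid\cF_{\sigma_{i-1}}\big]\le C.
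\]
\end{lemma}

\begin{proof}
Condition on $\cF_{\sigma_{i-1}}$. The vector $x=(\ord_pN_{\sigma_i-1})_{p\in\mathcal P}$ determines the product of the $t_i-1$ bases that follow $\sigma_{i-1}$. By \eqref{a3}, each value of $x$ therefore contributes at most $C$ to the mean of $t_i^{3/2}$. We have $t_i^{3/2}\rho_i^{-\beta}\le1+t_i^{3/2}(1+|x|)^{-\beta}$, and $\sum_x(1+|x|)^{-\beta}<\infty$. This gives the first bound. By \eqref{a2} and Azuma's inequality, $\PP(t_i^*=t)\le e^{-\eta^2t/8}$ for $t\ge1$, which gives the second.
\end{proof}

The next lemma is deterministic.

\begin{lemma}\label{lcharge}
For every $\eps>0$ there is $K$, independent of $v$ and $\omega$, such that
\[
\sum_{i=1}^r(\log\rho_i-K)_+\le\eps\sum_{i=1}^r(1+\log t_i+t_i^*).
\]
\end{lemma}

\begin{proof}
Let $S'$ be the union of $\cA$ and all lean intervals, and let $C_1=\lceil4\eta^{-1}\log_2B\rceil$. We claim that
\begin{equation}\label{eforce}
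[\sigma_i+x,\ \sigma_i+(C_1+1)x]\cap S'\ne\emptyset\quad\text{for all integers }1\le x\le e_i/C_1.
\end{equation}
Let $p$ be a prime attaining $e_i$, let $\sigma_j$ be the last active step before $\sigma_i+x$, and put $I=(\sigma_i-1,\sigma_j]$. The vector $V_I=N_{\sigma_i-1}-b_IN_{\sigma_j}$ is non-zero, since $b_{\sigma_i}$ does not divide $N_{\sigma_i-1}$. As $|V_I|\le B^x$, we get $\ord_pV_I\le x\log_2B<e_i$. Hence $N_{\sigma_j}\ne0$ and $\ord_pN_{\sigma_j}\le x\log_2B$. So $\sigma_{j+1}$ exists, and $(\sigma_j,\sigma_{j+1}]$ contains at most $x\log_2B+1$ full bases. This interval contains $\sigma_i+x$, and it is either lean or of length at most $C_1x$. The claim follows.

Put $Q=C_1+2$ and fix integers $M\ge1$ and $l\ge0$. For each $i$ with $\rho_i\ge Q^{l+M}$, apply \eqref{eforce} with $x=Q^l,\dots,Q^{l+M-1}$. This gives $M$ points of $S'$ in $[\sigma_i+Q^l,\sigma_i+Q^{l+M})$. The corresponding $\sigma_i$ are at least $Q^{l+M}$ apart, because $t_i\ge\rho_i$. Thus all the points obtained, together with $0$, are at least $Q^l$ apart. Between two consecutive ones, the numbers $\min\{1,t/Q^l\}$, with $t$ running over the gaps of $S'$, add up to at least one. Therefore
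\[
M\,\sharp\{i:\rho_i\ge Q^{l+M}\}\le\sum_{\text{gaps $t$ of }S'}\min\{1,t/Q^l\}.
\]
Summing over $l$ gives
\[
M\sum_i(\log_Q\rho_i-M)_+\le3\|S'\|\le3\sum_i(1+\log t_i+t_i^*),
\]
and it remains to take $M$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pgap}]
If $k$ is active, then $V_{\{k\}}\ne0$, so $|v_k-N_k|\ge1/(2B)$. Hence $v_{k+1}$ is at distance at least $1/(2B^2)$ from $\Z^2$. For a full base, $|\phi_b|$ is periodic and equals one only on $\Z^2$. By \eqref{a2} there is $c_0>0$ with $\E[|\phi_{b_{k+1}}(v_{k+1})|^{32\eta}\mid\cF_k]\le e^{-c_0}$ whenever $k$ is active. Consequently
\[
X_1=|\widehat\mu_\omega(v)|^{32\eta}e^{c_0r}
\]
has mean at most one. For small $\delta>0$, Lemma \ref{lmoment}, Jensen's inequality and successive conditioning show that the same holds for
\[
X_2=e^{-C\delta r}\prod_ie^{\delta t_i^*},\qquad
X_3=e^{-C\delta r}\prod_{t_i<T}\big(t_i^{3/2}\rho_i^{-\beta}\big)^\delta\prod_{t_i\ge T}\delta\,t_i^{3/2}\rho_i^{-\beta},
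\]
with $C$ independent of $\delta$ and $T$. By H\"older's inequality, $X=X_1^{1/16}X_2^{1/16}X_3^{7/8}$ has mean at most one.

Let $K_1$ and $K_2$ be given by Lemma \ref{lcharge} for $\eps=1/(32\beta)$ and $\eps=\delta/(32\beta)$. Then
\begin{multline*}
\delta\beta\sum_{t_i<T}\log\rho_i+\beta\sum_{t_i\ge T}\log\rho_i\\
\le\delta\beta K_1r+\beta K_2\,\sharp\{i:t_i\ge T\}+\frac\delta{16}\sum_i(1+\log t_i+t_i^*).
\end{multline*}
Since $\frac78\cdot\frac32-\frac1{16}=\frac54$ and $K_1$ does not depend on $\delta$, it follows that
\[
X\ge|\widehat\mu_\omega(v)|^{2\eta}\,e^{(c_0/16-C\delta)r}\prod_{t_i\ge T}\delta e^{-\beta K_2}\,t_i^{5/4}.
\]
Choose $\delta$ with $C\delta\le c_0/32$. Then $X\ge|\widehat\mu_\omega(v)|^{2\eta}\Psi_{c_0/32,T}(\cA)$ for all large $T$.
\end{proof}

\section{Proof of Proposition \ref{plocal}}\label{slocal}

We choose a frequency at random on a line and estimate the entropy of its digits. The plan is that of Hochman \cite{Ho}, in the form used for ergodic measures by Jordan and Rapaport \cite{JR}: entropy along the line forces local uniformity across it. Their errors are proportional to the number of scales, and ours must be proportional to $\|S\|$. So we prove the inverse statement that we need directly, in Lemma \ref{linverse}.

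Assume $|\theta-\theta_0|\le1$, and put $\ell(x,y)=x+\theta y$ and $Y_I=\lfloor\ell(V_I)\rfloor$. To avoid boundary terms, set $b_k=2$ and $N_k=2^{-k}N_0$ for $k\le0$. These steps are inactive, and \eqref{eV} still holds. For $K=(j,j']$ contained in $J=(k,l]$ write $K^+=(j',l]$. By \eqref{eV},
\begin{equation}\label{eY}
Y_J/b_{(k,j]}=Y_K+b_K\ell(V_{K^+})+O(1).
\end{equation}
In particular, $Y_J$ and $V_{K^+}$ leave only $O(1)$ possible values for $Y_K$.

In the next two lemmas $\omega$ and $S$ are fixed, and $v$ is any random vector with $\cA(v,\omega)\subset S$. An interval $I$ is \emph{occupied} if it meets $S$ and \emph{empty} otherwise, and we put $\chi(I)=1$ or $0$ accordingly. We write $H$ for Shannon entropy and $\MI$ for mutual information, and set
\[
h(I)=H(V_I),\qquad f(I)=H(V_I\mid Y_I).
\]
Then $f(I)\le h(I)\le C\sharp(I\cap S)$. If $J$ is partitioned into intervals $K$, then by revealing the $V_K$ from right to left and using \eqref{eY} we obtain
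\begin{equation}\label{esub}
h(J)\le\sum_Kh(K),\qquad f(J)\le\sum_K\big(f(K)+(C_0-1)\chi(K)\big)
\end{equation}
for some constant $C_0\ge1$.

Let $J=(k,l]$ be cut into \emph{blocks} $K$ of length $L$, and let $I$ be an interval immediately to the right of $J$. Our error terms are
\begin{align*}
\cD_L(J)&=\sum_K\big(f(K)+C_0\chi(K)\big)-f(J),\\
\cD(J,I)&=(h+f)(J)+(h+f)(I)-(h+f)(J\cup I)+2C_0\chi(J\cup I).
\end{align*}
By \eqref{esub}, $\cD_L(J)\ge\sum_K\chi(K)$ and $\cD(J,I)\ge\chi(J\cup I)$.

Suppose that a finite set $\cY_K\subset\Z$ is given for each occupied block. Define
\[
c_K=\begin{cases}0&\text{if $K$ is empty},\\ \log\sharp\cY_K&\text{if $K$ is occupied and }Y_K\in\cY_K,\\ \log b_K&\text{otherwise.}\end{cases}
\]
For an integer $z$ and $k\le j\le l$ put
\[
A=Y_J+z,\qquad q_j=b_{(k,j]},\qquad A_j=\lfloor A/q_j\rfloor.
\]
A \emph{$j$-cell} is a set $\Z\cap[nq_j,(n+1)q_j)$ with $n\in\Z$. For $K=(j,j']\subset J$ let $\iota_K$ be the conditional information of $A_j$ given $A_{j'}$, that is, minus the logarithm of the conditional probability of the observed value. It is non-negative and additive over adjacent intervals.

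\begin{lemma}\label{lloc}
For every $z$ we have $\sum_K\E(\iota_K-c_K)_+\le C\cD_L(J)$, the sum being over the blocks of $J$.
\end{lemma}

\begin{proof}
We may assume that $J$ is occupied, as otherwise $A$ is constant. Merge each maximal run of empty blocks into one interval. This gives a partition of $J$ into $O(\cD_L(J))$ \emph{pieces}. For a piece $K=(j,j']$, \eqref{eY} gives
\[
H(A_j\mid A_{j'},V_{K^+})\ge H(Y_K\mid V_{K^+})-O(1)\ge h(K\cup K^+)-h(K^+)-f(K)-O(1).
\]
On the other hand, the sum of $H(A_j\mid A_{j'})$ over the pieces is at most $H(Y_J)=h(J)-f(J)$. Subtracting, we obtain
\begin{equation}\label{eloc}
\sum_{\text{pieces}}\MI(A_j;V_{K^+}\mid A_{j'})\le C\cD_L(J).
\end{equation}
Let $\iota'_K$ be the conditional information of $A_j$ given $(A_{j'},V_{K^+})$, and put $c_K=0$ for an empty piece. Given $V_{K^+}$, the variable $A_j$ takes $O(b_K)$ values. It takes $O(\sharp\cY_K)$ values on the event $Y_K\in\cY_K$, and $O(1)$ values if $K$ is empty. Hence $\E e^{\iota'_K-c_K}=O(1)$. Also $\E e^{\iota'_K-\iota_K}\le1$, so the negative part of $\iota_K-\iota'_K$ has mean at most one. Thus
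\[
\E(\iota_K-c_K)_+\le\MI(A_j;V_{K^+}\mid A_{j'})+O(1).
\]
Now sum over the pieces and use \eqref{eloc}. For an empty piece, $\iota_K$ is the sum of the informations of its blocks, so this proves the lemma.
\end{proof}

Fix $\gamma\in(0,1]$ and an integer $R$ with $\gamma RL\ge8$. The \emph{window} $W$ of a block is the union of the $R$ blocks immediately to its right. It is \emph{thin} if
\[
\sum_{K\subset W}c_K\le\log b_W-\gamma RL.
\]
Let $n(J)$ be the expected number of occupied blocks of $J$ whose window is contained in $J$ and is not thin.

\begin{lemma}\label{linverse}
Suppose that $b_J|\ell(V)|\ge1$ for all $V\in\Z^2$ with $0<|V|\le2b_I$. Then
\[
f(I)\le CL\,n(J)+C\gamma^{-1}\cD_L(J)+C_{L,R}\,\cD(J,I),
\]
where only the last constant depends on $L$ and $R$.
\end{lemma}

\begin{proof}
We may assume that $I$ is occupied, so that $\cD(J,I)\ge1$. Put
\[
U=\lfloor b_J\ell(V_I)\rfloor-b_JY_I\in[0,b_J),\qquad U_j=\lfloor U/q_j\rfloor,\qquad X=A+U.
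\]
By hypothesis $(Y_I,U)$ determines $V_I$. By \eqref{eV}, $Y_{J\cup I}$ leaves $O(1)$ values for the pair $(X,Y_I)$. Hence
\[
H(V_I\mid X,Y_I)\ge H(V_I\mid Y_{J\cup I})-O(1)\ge f(J\cup I)-f(J)-O(1).
\]
Since also $\MI(A;V_I)\le h(J)+h(I)-h(J\cup I)$, we have for every $z$
\begin{equation}\label{emi}
\MI(A;V_I)+\MI(X;V_I\mid Y_I)\le C\cD(J,I).
\end{equation}

\emph{Step 1: entropy gives separated pairs.} Write $f(I)=H(U\mid Y_I)$ as the sum of $H(U_j\mid U_{j'},Y_I)$ over the pieces $(j,j']$ of the previous proof. Add $X$ to the conditioning for the empty pieces, and $A$ for the occupied blocks. By the chain rule and \eqref{emi}, the total loss is at most $C\cD(J,I)$. For an empty piece,
\[
H(U_j\mid U_{j'},Y_I,X)\le H(A_j\mid A_{j'})+O(1),
\]
because $A=X-U$. By Lemma \ref{lloc}, these terms add up to at most $C\cD_L(J)+C$.

For an occupied block $K=(j,j']$, let $U'$ be a conditionally independent copy of $U$ given $(U_{j'},Y_I,Y_J)$. Then $|U-U'|<q_{j'}$. Put $p_K=\PP(|U-U'|\ge q_j)$. Conditioning on $U'$ and on whether this event occurs, we get $H(U_j\mid U_{j'},Y_I,A)\le\log6+p_K\log b_K$. Altogether
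\begin{equation}\label{estep1}
f(I)\le CL\sum_{K\text{ occupied}}p_K+C\cD_L(J)+C\cD(J,I).
\end{equation}
At most $R$ blocks have a window that is not contained in $J$. They contribute at most $C_{L,R}\cD(J,I)$, and we disregard them from now on.

\emph{Step 2: separated pairs give uniformity.} Let $K=(j,j']$ be occupied, with window $W=(j',j'']$. Put
\[
n_0=B^{(R+1)L},\qquad\zeta=\frac1{2n_0^2},\qquad g=\max\{k,\ j-\lceil\log_2n_0\rceil\}.
\]
Let $Q$ be the $j''$-cell containing $A$, let $\rho$ be the law of $A$ conditioned to lie in $Q$, and let $\lambda$ be the law of $X$ given $Y_I$. Say that $(A,Y_I,U)$ is \emph{good for $K$} if
\begin{equation}\label{egood}
\Big|\rho(E)-\frac{\lambda(E+U)}{\lambda(Q+U)}\Big|\le\zeta\quad\text{for every union $E\subset Q$ of $g$-cells.}
\end{equation}
The two terms in \eqref{emi} are the mean relative entropies of the law of $A$ given $V_I$ with respect to the law of $A$ and with respect to $\lambda(\cdot+U)$. Expand them by the chain rule along the cells. The levels in $(g,j'']$ contribute the mean relative entropies of the same measures conditioned on $Q$ and evaluated on $g$-cells. Each level lies in $O_{L,R}(1)$ of the intervals $(g,j'']$. So the inequalities of Pinsker and Markov give, for every $z$,
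\begin{equation}\label{ebad}
\sum_K\PP\big((A,Y_I,U)\text{ is not good for }K\big)\le C_{L,R}\,\cD(J,I).
\end{equation}
The triple $(A,Y_I,U')$ has the same law as $(A,Y_I,U)$.

Suppose that both triples are good, that $\delta=U-U'$ satisfies $|\delta|\ge q_j$, and that $A$ is at distance at least $q_{j''}/4$ from $\Z\setminus Q$. We claim that
\begin{equation}\label{eflat}
\iota_W\ge\log b_W-4.
\end{equation}
By symmetry we may assume $\lambda(Q+U')\le\lambda(Q+U)$. Let $E_0$ be the $j'$-cell containing $A$, and let $E_{i+1}$ be the union of the $g$-cells meeting $E_i+\delta$. Consider the indices $0\le i\le q_{j''}/(8|\delta|)$. They satisfy $i\le n_0$ and $i(q_g-1)\le q_j$. So $E_i$ lies within $2q_{j'}$ of $A+i\delta$, and $E_i\subset Q$ because $b_W\ge2^8$. Since $E_{i+1}+U'\supset E_i+U$, two applications of \eqref{egood} give $\rho(E_{i+1})\ge\rho(E_i)-2\zeta$. No point lies in more than $5q_{j'}/|\delta|$ of the sets $E_i$, and hence
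\[
\frac{q_{j''}}{8|\delta|}\big(\rho(E_0)-2n_0\zeta\big)\le\frac{5q_{j'}}{|\delta|}.
\]
Thus $e^{-\iota_W}=\rho(E_0)\le41/b_W$, which proves \eqref{eflat}.

\emph{Step 3: thin windows are rarely uniform.} Take $z$ uniform in $\{0,\dots,b_J-1\}$ and independent of everything else, the quantities $\iota$ being computed for each fixed $z$. Whatever the values of $Y_J,U,U'$, the condition on the position of $A$ in $Q$ has probability at least $\frac12$. By Step 2,
\[
\sum_Kp_K\le2\sum_K\PP\big(\text{\eqref{eflat} holds for the window of }K\big)+C_{L,R}\,\cD(J,I).
\]
If \eqref{eflat} holds and $W$ is thin, then $\sum_{K'\subset W}(\iota_{K'}-c_{K'})_+\ge\gamma RL/2$. Each block lies in at most $R$ windows. By Markov's inequality and Lemma \ref{lloc}, the sum on the right is therefore at most $n(J)+C\cD_L(J)/(\gamma L)$. Inserting this in \eqref{estep1} completes the proof.
\end{proof}

Next we show that the error terms are small on average. Consider a sequence of slopes $\theta\to\theta_0$, of sets $S$ with $\|S\|\to\infty$, and of random pairs $(\omega,v)$ with $\cA(v,\omega)\subset S$. We suppress the index of the sequence, and the law of $\omega$ is arbitrary here. The sets $\cY_K$ may depend on $\omega$. All the quantities above are computed for fixed $\omega$ and then averaged over $\omega$. Put $\kappa=\lceil2\log_2B\rceil$, and for a given $\tau$ write
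\[
I_k=(k,k+\tau],\qquad J_k=(k-\kappa\tau,k].
\]

\begin{lemma}\label{laverage}
Fix $\gamma$. After passing to a subsequence, there are numbers $\eps_L\to0$ with the following property. For all $L,R$ with $\gamma RL\ge8$ there are arbitrarily large multiples $\tau$ of $L$ such that, far enough along the sequence,
\[
\frac1{\tau\|S\|}\sum_{k\in\Z}\big(f(I_k)-CL\,n(J_k)\big)_+\le\eps_L.
\]
\end{lemma}

\begin{proof}
Pass to a subsequence along which the limits
\[
\overline F(L)=\lim\frac1{L\|S\|}\sum_{k\in\Z}F((k,k+L]),\qquad F=h,f,\chi,
\]
exist for every $L$. They are bounded. If $t_i$ are the gaps of $S$, then
\[
\frac1L\sum_k\chi((k,k+L])\le1+\sum_i\min\Big\{1,\frac{t_i}L\Big\}\le1+\frac{\|S\|}{1+\log L},
\]
so $\overline\chi(L)\to0$. Cutting an interval of length $L'$ into blocks of length $L$ and a remainder, we get from \eqref{esub}
\[
\overline F(L')\le\overline F(L)+C\overline\chi(L)+CL\overline\chi(L'),\qquad F=h,f.
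\]
Hence $\overline h(L)$ and $\overline f(L)$ converge as $L\to\infty$.

It follows that the limit of $(\tau\|S\|)^{-1}\sum_k\cD(J_k,I_k)$ tends to zero as $\tau\to\infty$. The limit of $(\tau\|S\|)^{-1}\sum_k\cD_L(J_k)$ is $\kappa(\overline f(L)+C_0\overline\chi(L)-\overline f(\kappa\tau))$. This does not involve $R$, and it tends to zero when $\tau\to\infty$ and then $L\to\infty$.

It remains to check the hypothesis of Lemma \ref{linverse}. Let $q$ be a large continued fraction denominator of $\theta_0$, so that $|m+n\theta_0|>1/(2q)$ for all integers $m$ and $0<|n|<q$. Let $\tau$ be the largest multiple of $L$ with $2B^\tau<q$. Then $|\ell(V)|>2^{-\kappa\tau}$ for $0<|V|\le2B^\tau$ when $\theta=\theta_0$, and hence also when $\theta$ is close to $\theta_0$.
\end{proof}

We apply this twice, first with $S$ an interval. For an interval $I$ of positive integers define
\[
w_I(V)=\sup\Big\{\prod_{j\in I}|\phi_{b_j}(v_j)|^{2-2\eta}:v\in\R^2,\ V_I=V\Big\},
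\]
with $w_I(V)=0$ if there is no such $v$. Put
\[
Z_I(y)=\sum_{\lfloor\ell(V)\rfloor=y}w_I(V),\qquad M_I=\max\{1,\max_yZ_I(y)\},\qquad a_I=b_In_I^{\eta-1},
\]
where $n_I=\prod_{j\in I}\sharp D_{b_j}$. These depend on $\omega$ only through the bases in $I$.

For $I=(k,l]$, the product $\prod_{j\in I}\phi_{b_j}(v_j)$, as a function of $v_k$, is the Fourier transform of the uniform measure on $n_I$ distinct points. These points lie in a fixed ball and in a translate of $b_I^{-1}\Z^2$. By Sobolev's inequality and Parseval's identity, the suprema of the squared modulus of this function on the unit squares centred at the $V\in\Z^2$ with $|V|\le b_I$ add up to at most $Cb_I^2/n_I$. H\"older's inequality now gives
\begin{equation}\label{esum}
\sum_yZ_I(y)\le C_2b_Ia_I.
\end{equation}

We also record a consequence of Jensen's inequality. Let $Z_\omega\ge0$ have mean $Z>0$, and let $\E^*$ denote expectation with respect to the density $Z_\omega/Z$. Then for every positive random variable $M$,
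\begin{equation}\label{ejensen}
\log Z\le\E^*\log(Z_\omega/M)+\log\E M.
\end{equation}

\begin{lemma}\label{ldense}
Let $M(n)$ be the supremum of $\E M_{(0,n]}$ over all admissible sequences, for $\theta=\theta_0$. Then $\frac1n\log M(n)\to0$.
\end{lemma}

\begin{proof}
By \eqref{eY} we have $M_{J\cup I}\le CM_JM_I$, so $M(n+n')\le CM(n)M(n')$, and $\alpha=\lim\frac1n\log M(n)$ exists. Suppose that $\alpha>0$.

For each $n$ take an admissible sequence attaining at least half of $M(n)$. For each $\omega$ take a value $y$ maximising $Z_{(0,n]}$. For each $V$ contributing to $Z_{(0,n]}(y)$ take a frequency $v$ with $V_{(0,n]}=V$ whose weight $w(v)=\prod_{j\le n}|\phi_{b_j}(v_j)|^{2-2\eta}$ is at least $w_{(0,n]}(V)/2$. By periodicity we may arrange that $N_n=0$, so that $\cA\subset S=(0,n]$. Let $Z_\omega$ be the sum of these weights. Then $Z=\E Z_\omega\ge e^{\alpha n-o(n)}$.

Choose $\omega$ with density $Z_\omega/Z$, and then $v$ with probability $w(v)/Z_\omega$. As $w\le1$, \eqref{ejensen} gives $f((0,n])\ge\E^*\log Z_\omega\ge\log Z$. By \eqref{esub},
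\begin{equation}\label{elower}
\liminf_{n\to\infty}\frac1{\tau n}\sum_kf(I_k)\ge\alpha-\frac C\tau.
\end{equation}

Take $R=1$ and $\gamma=\eta$. For a block $K\subset(0,n]$ let
\[
\cY_K=\{y:Z_K(y)>C_2e^{\eta L}a_K\},
\]
and let $\cY_K=\emptyset$ for the other blocks. By \eqref{esum}, the window $K$ is thin whenever $Y_K\in\cY_K$. Fix a partition of $\Z$ into blocks, and let $X$ be the number of its blocks $K\subset(0,n]$ with $Y_K\notin\cY_K$. Summing over the $V_K$ one block at a time and using \eqref{eY}, we find
\[
Z\,\E^*e^{\alpha LX}\le C_L\,\E\prod_KC\big(M_K+e^{(\alpha+\eta)L}a_K\big)\le C_L\big(CM(L)+Ce^{\alpha L}\big)^{n/L}.
\]
The second inequality follows from \eqref{a1} by successive conditioning. By Jensen's inequality, $\limsup_n L\,\E^*X/n\to0$ as $L\to\infty$, uniformly over the $L$ partitions. Hence $\limsup_n(\tau n)^{-1}\sum_kL\,n(J_k)\to0$ as $L\to\infty$, uniformly in $\tau$. Since $\|S\|=n$, Lemma \ref{laverage} now contradicts \eqref{elower}.
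\end{proof}

\begin{proof}[Proof of Proposition \ref{plocal}]
Let $Z_\omega$ be the integral in the statement, and $Z=\E Z_\omega$. If the proposition fails, then there is a sequence of slopes $\theta\to\theta_0$, sets $S$ and admissible sequences with $Ze^{-\eps\|S\|}\to\infty$. When $\cA\subset S$ we have $N_n=0$, and so $N_0=V_{(0,n]}$, for all $n\ge\max S$. Thus $N_0$ takes at most $e^{C\sharp S}$ values, each on a set of $\xi$ of length at most one. It follows that $\|S\|\to\infty$.

Choose $\omega$ with density $Z_\omega/Z$, and then $\xi$ with density proportional to the integrand. We apply Lemma \ref{laverage} with $\gamma=\frac13$ and all $\cY_K=\emptyset$. A window is then thin as soon as half of its blocks are empty.

Fix $L$. Let $G_R$ be the union of all intervals of length at least $R$ in which $S$ has density at least $1/(2L)$. These sets decrease with $R$. A subcover of multiplicity two shows that $\sharp G_R\le4L\sharp S$. Passing to a subsequence, we may assume that $u(R)=\lim\sharp G_R/\|S\|$ exists for all $L$ and $R$. An occupied block whose window is not thin lies in $G_R$. Call $I_k$ \emph{crowded} if $J_k\cup I_k$ meets $G_\tau$. Then
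\begin{equation}\label{euncrowded}
L\,n(J_k)\le\sharp\big(J_k\cap(G_R\setminus G_\tau)\big)\quad\text{if $I_k$ is not crowded.}
\end{equation}

Now restrict $k\ge0$ to one residue class modulo $\tau$. The components of $G_\tau$ have length at least $\tau$, so at most $CL\|S\|/\tau$ of these $I_k$ are crowded. Let $M$ be the product of $M_{I_k}$ over the crowded ones. For fixed $\omega$ we have
\[
\log Z_\omega\le H(N_0)+\E\log|\widehat\mu_\omega(v)|^{2-2\eta}
\]
and $f(I)+\E\log w_I(V_I)\le\log M_I$, both by Jensen's inequality. Since $\ell(N_0)=O(1)$, these two bounds and \eqref{esub} give
\[
\log(Z_\omega/M)\le C\tau+C\sum_k\chi(I_k)+\sum_{I_k\text{ not crowded}}f(I_k).
\]
Once $\theta$ is close enough to $\theta_0$ in terms of $\tau$, each $M_{I_k}$ is at most three times its value at $\theta_0$. Successive conditioning then gives $\log\E M\le CL\|S\|\tau^{-1}\log(3M(\tau))$.

We insert these estimates in \eqref{ejensen}, average over the residue class, divide by $\|S\|$ and pass to the limit. By Lemma \ref{laverage} and \eqref{euncrowded},
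\[
\eps\le C\overline\chi(\tau)+CL\,\frac{\log(3M(\tau))}\tau+C\big(u(R)-u(\tau)\big)+\eps_L
\]
for arbitrarily large $\tau$. Let $\tau\to\infty$, using Lemma \ref{ldense}, then $R\to\infty$, and finally $L\to\infty$. The right-hand side tends to zero, which is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{tmodel}, \ref{tset} and \ref{tmeasure}}\label{smain}

\begin{proof}[Proof of Theorem \ref{tmodel}]
The group $\Gamma$ has rank two. Otherwise the $n_I$ points considered before \eqref{esum} would be collinear, so that $n_I\le Cb_I$ and $a_I\ge c$ for all $I$, contrary to \eqref{a1}. Hence a rational linear map takes $\Gamma$ to $\Z^2$. Near $\theta_0$ it changes slopes by a rational M\"obius map, and projections by factors bounded away from zero and infinity. We may therefore assume that $\Gamma=\Z^2$.

Take $c$ and a large integer $T$ from Proposition \ref{pgap}, and write $\Psi=\Psi_{c,T}(\cA(v,\omega))$. By the Cauchy--Schwarz inequality,
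\begin{equation}\label{ecs}
|\widehat\mu(v)|^2\le\E\big[|\widehat\mu_\omega(v)|^{2\eta}\Psi\big]\,\E\big[|\widehat\mu_\omega(v)|^{2-2\eta}\Psi^{-1}\big]\le\E\big[|\widehat\mu_\omega(v)|^{2-2\eta}\Psi^{-1}\big].
\end{equation}
Let $S$ be the union of those intervals $((j-1)T,jT]$ that meet $\cA$, and let $g_1,\dots,g_n$ be the gaps of the set of their indices $j$. Each $g_i\ge2$ gives a gap of $\cA$ longer than $(g_i-1)T$. Hence
\[
\Psi\ge e^{cn}\prod_{g_i\ge2}(g_iT/2)^{6/5},\qquad\|S\|\le nT+\sum_{g_i\ge2}\log(g_iT).
\]
Apply Proposition \ref{plocal} with $\eps=\min\{c/(2T),1/10\}$ and sum over all such $S$. By \eqref{ecs}, for $\theta$ near $\theta_0$,
\[
\int|\widehat\mu(-\theta\xi,\xi)|^2\,d\xi\le C_T\sum_{n\ge0}e^{-cn/2}\Big(1+3\sum_{g\ge2}(gT)^{-11/10}\Big)^n.
\]
The series converges if $T$ was chosen large enough. Plancherel's theorem completes the proof.
\end{proof}

The uniformity in Theorem \ref{tmodel} lets us pass from projections to slices. For a word $w$ over $\mathcal I$, write $F_w(x)=(x+d_w)/m_w$ for the corresponding composition. Note that
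\begin{equation}\label{eprefix}
d_{zw}-d_{zw'}=d_w-d_{w'}\quad\text{for every word $z$, if }m_w=m_{w'}.
\end{equation}

\begin{lemma}\label{lslice}
Suppose that $\mu=\E\mu_\omega$ comes from an admissible sequence, is supported on $\Lambda$, and gives mass $O(r^t)$ to every ball of radius $r$, where $t>1$. If $\theta$ lies in one of the neighbourhoods given by Theorem \ref{tmodel}, then $\Lambda_\theta$ has positive measure and
\[
t-1\le\dim_HE_{\theta,a}\le\overline{\dim}_BE_{\theta,a}\le s-1\quad\text{for almost every }a\in\Lambda_\theta.
\]
\end{lemma}

\begin{proof}
Let $r=2^{-n}$. The number of dyadic squares of side $r$ meeting $E_{\theta,a}$ has integral at most $r^{1-s-o(1)}$ with respect to $a$. The upper bound follows by the Borel--Cantelli lemma.

Condition on the bases and digits up to the first $k$ with $b_1\cdots b_k\ge1/r$. This writes $\mu$ as an average of copies of measures coming from admissible sequences, scaled by factors comparable to $r$. By Theorem \ref{tmodel}, each copy projects to a density of $L^2$ norm $O(r^{-1/2})$. So for a dyadic square $Q$ of side $r$,
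\[
\|\proj_\theta(\mu|_Q)\|_2\le Cr^{-1/2}\mu(CQ),
\]
where $CQ$ is a concentric enlargement. Let $\varphi$ be the density of $\proj_\theta\mu$, and let $\mu_a$ be the conditional measures of $\mu$ on the slices. The density of $\proj_\theta(\mu|_Q)$ is $\varphi(a)\mu_a(Q)$, and therefore
\[
\int\varphi(a)^2\sum_Q\mu_a(Q)^2\,da\le Cr^{-1}\sum_Q\mu(CQ)^2\le Cr^{t-1}.
\]
Summing over $n$, we see that for almost every $a$ with $\varphi(a)>0$ the measure $\mu_a$ has finite energy in every dimension below $t-1$. Thus $\dim_HE_{\theta,a}\ge t-1$ on a compact set $E\subset\Lambda_\theta$ of positive measure.

The same bound holds on $E'=\bigcup_w(E+\proj_\theta d_w)/m_w$. Every interval of radius $r\le1$ centred in $\Lambda_\theta$ contains one of these copies of $E$ with $1/m_w\ge cr$. Hence $\Lambda_\theta\setminus E'$ has no density points, and so it is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tset}]
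Let $m_1,m_2,m_3$ be multiplicatively independent, and fix $1<t<t'<s$. There are arbitrarily large $b_0$ for which one can find a set $\mathcal W$ of at least $b_0^{t'}$ words $w$ with $m_w=b_0$ and pairwise disjoint images $F_w(\Lambda)$. Indeed, as in \cite{PS}, take a maximal disjoint family of cylinders of size comparable to $r$. It has at least $r^{-s+o(1)}$ members, and their ratios take only $r^{-o(1)}$ values.

Let $z$ be a fixed word containing every letter. For $i\in\{1,2\}$ and $j\in\{1,3\}$ we use the base $m_zm_im_jb_0$ with the digits $\{d_{zijw}:w\in\mathcal W\}$. For a fixed sequence of bases the cylinders are disjoint, so the digit sums are distinct. By \eqref{eprefix} all four bases are full, which gives \eqref{a2}. If $b_0$ is large, then $\sharp\mathcal W\ge B^t$. This gives \eqref{a1} for small $\eta$. It also shows that every $\mu_\omega$ gives mass $O(r^t)$ to balls of radius $r$, uniformly in $\omega$.

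By \cite[Theorem 1.1]{BPP} there is an integer-valued process $(\Sigma_n)$ with increments $\pm1$ such that
\[
\PP(\Sigma_{k+n}=x\mid\Sigma_0,\dots,\Sigma_k)\le Cn^{-3/4}\quad\text{for all }k\ge0,\ n\ge1,\ x\in\Z.
\]
Let the increments of two independent copies select $i$ and $j$ at each step. A product of $n$ consecutive bases then has the form
\[
(m_zm_1^2b_0)^n\,(m_2/m_1)^x\,(m_3/m_1)^y,
\]
where $x$ and $y$ count the upward steps of the two copies. The three numbers in brackets are multiplicatively independent, after appending the letter $1$ to $z$ if necessary. So the product determines $n$, $x$ and $y$, and \eqref{a3} holds for small $\eta$.

By Lemma \ref{lslice}, $\Lambda_\theta$ has positive measure for all $\theta$ in an open set containing the irrationals. For irrational $\theta$ we may let $t\to s$ along a sequence, which shows that $\theta$ is not exceptional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmeasure}]
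For a large $L$, let $\cB$ be the set of the $m_w$ with $w\in\mathcal I^L$, and let $D_b=\{d_w:w\in\mathcal I^L,\ m_w=b\}$. By the open set condition distinct words give distinct maps, so the digit sums are distinct. Let the $b_k$ be independent with $\PP(b_k=b)=b^{-s}\sharp D_b$. Then $\mu=\nu$. Since
\[
\E\big[b_1/\sharp D_{b_1}\big]=\sum_{b\in\cB}b^{1-s}\le(L+1)^{\sharp\mathcal I}\,2^{-(s-1)L}<1,
\]
condition \eqref{a1} holds for small $\eta$.

Consider all pairs of words $(w,w')$ of equal length with $m_w=m_{w'}$. The differences $d_w-d_{w'}$ generate a subgroup of $\Z^2$, and finitely many pairs $(w_j,w_j')$ suffice to generate it. Form a word of length $L$ by concatenating all the $w_j$, all the letters, and some padding. Let $b$ be its base. The word can be rearranged to end in any given $w_j$, so $D_b-D_b$ contains all the generators, by \eqref{eprefix}. Thus $b$ is full, and \eqref{a2} holds for small $\eta$.

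The vectors of prime exponents of $b_1\cdots b_n$ form a random walk $\Sigma_n$ with bounded steps and mean step $\bar x\ne0$. The steps span a linear space of dimension at least four. Let $r\ge3$ be the dimension of their affine span. The local limit theorem for one half of the steps and Hoeffding's inequality for the other give
\[
\PP(\Sigma_n=x)\le Cn^{-r/2}e^{-c|x-n\bar x|^2/n}.
\]
If $r\ge4$, then summing over $n$ gives \eqref{a3}. If $r=3$, then the affine span misses the origin, so $x$ determines $n$, and \eqref{a3} holds again.

Let $\mathcal E$ be the complement of the union of the open neighbourhoods given by Theorem \ref{tmodel}. Then (1) holds, and (2) follows from Lemma \ref{lslice} with $t=s$.
\end{proof}

\section{Proof of Theorem \ref{tsharp}}\label{ssharp}

We build a carpet some of whose Fourier coefficients are exact multiples of the Green function of a random walk in $\Z^3$. Let
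\[
\psi(a)=\prod_{p\in\{3,5,7\}}\big(\mathbf 1\{a\equiv0\bmod p\}-\mathbf 1\{a\equiv1\bmod p\}\big).
\]
We use the maps $x\mapsto(x+d)/m$, $d\in D_m$, where
\begin{gather*}
D_3=\{0,1,2\}\times\{0\},\qquad D_5=\{0,\dots,4\}\times\{2\},\qquad D_7=\{0,\dots,6\}\times\{5\},\\
D_{105}=\{(a,35+y)\in\Z^2:0\le a<105,\ 0\le y\le\psi(a)\}.
\end{gather*}
The rank is three, and the open unit square satisfies the open set condition. We have $\sharp D_m=m$ for each $m$, so $\sum_mm^{1-s}=1$ and $s>1$. The set $\Lambda_0$ is null, because $\frac13+\frac15+\frac17+\frac2{105}<1$.

Let $b_1,b_2,\dots$ be independent with $\PP(b_k=m)=m^{1-s}$. In this section $g$ ranges over the integers $3^a5^b7^c$ with $a,b,c\ge0$, and $G(g)$ is the probability that $b_1\cdots b_n=g$ for some $n\ge0$. Put
\[
\mathcal V=\{(q,105p):p,q\in\Z,\ \gcd(q,105)=1\},\qquad\mathcal V^*=\{v\in\mathcal V:\widehat\nu(v)\ne0\}.
\]

\begin{lemma}\label{lgreen}
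We have $\widehat\nu(gv)=G(g)\widehat\nu(v)$ for all $v\in\mathcal V$. The set of directions of the vectors in $\mathcal V^*$ is non-empty and has no isolated points.
\end{lemma}

\begin{proof}
For $g>1$ and $v\in\mathcal V$, the number $\phi_m(gv/m)$ is one if $m$ divides $g$ and zero otherwise. This is clear for $m=3,5,7$. For $m=105$, column $a$ contains $1+\psi(a)$ digits, and the Fourier transform of $\psi$ on $\Z/105\Z$ is supported on the units. Therefore $\widehat\nu(gv)=\sum_{m\mid g}m^{1-s}\widehat\nu(gv/m)$. This is also the recursion satisfied by $G$, which proves the first claim.

The projection of $\nu$ to the $x$-axis is not Lebesgue measure on $[0,1]$, since that measure is not stationary when $\psi\ne0$. So $\widehat\nu(n,0)\ne0$ for some integer $n\ne0$, and by the first claim some $(q,0)$ lies in $\mathcal V^*$. The numbers $\widehat\nu(q,105p)$, $p\in\Z$, are the Fourier coefficients of a non-zero complex measure on the circle carried by the null set $105\Lambda_0\bmod1$. They cannot vanish for all $p\ne0$. Thus $\mathcal V^*$ contains two non-parallel vectors.

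Let $v,v'\in\mathcal V^*$ be non-parallel. For large $N$ put $n=\lceil\sqrt N\rceil$ and $\mathcal G=\{g\le e^N:105^n\mid g\}$. For $g\in\mathcal G$, we iterate the self-similarity $n$ times and use the first claim and the Lipschitz continuity of $\widehat\nu$. This gives
\[
\widehat\nu(gv+v')=\widehat\nu(v)\,\E\Big[G\big(g/b_{(0,n]}\big)\prod_{j\le n}\phi_{b_j}\big(v'/b_{(0,j]}\big)\Big]+O(2^{-n}).
\]
For $b\mid105^n$, the sum $\sum_{g\in\mathcal G}G(g/b)$ is the expected time that the walk started at $b$ spends in $\mathcal G$. It equals $N/\E\log b_1+o(N)$, uniformly in $b$. Since $\sharp\mathcal G=O(N^3)$,
\[
\frac1N\sum_{g\in\mathcal G}\widehat\nu(gv+v')\longrightarrow\frac{\widehat\nu(v)\widehat\nu(v')}{\E\log b_1}\ne0.
\]
Hence $gv+v'\in\mathcal V^*$ for arbitrarily large $g$. The directions of these vectors differ from that of $v$ and converge to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tsharp}]
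Let $\bar x$ be the mean step of the walk of prime exponents. The walk spends expected time at least $cn$ among the $O(n^2)$ lattice points within $C\sqrt n$ of the segment from $n\bar x$ to $2n\bar x$. By the Cauchy--Schwarz inequality, the sum of $G^2$ over these points is bounded below. Hence $\sum_gG(g)^2=\infty$.

Let $v\in\mathcal V^*$, and suppose that the image of $\nu$ under $x\mapsto\langle v,x\rangle$ is absolutely continuous. Kittle and Kogler \cite[Theorem 1.1]{KK2} proved that an absolutely continuous self-similar measure has a density in $L^p$ for some $p>1$. Its periodisation is then in $L^p(\R/\Z)$, and has Fourier coefficient $G(g)\widehat\nu(v)$ at $g$. On the other hand,
\[
\Big\|\sum_gc_ge^{2\pi igx}\Big\|_{L^q(\R/\Z)}\le C_q\Big(\sum_g|c_g|^2\Big)^{1/2}\quad\text{for every }q<\infty.
\]
This is due to Gundy and Varopoulos \cite{GV}. It follows from Khintchine's inequality, because Burkholder's inequality bounds on $L^q$ every Fourier multiplier that is a sign depending only on $\ord_3$, only on $\ord_5$ or only on $\ord_7$. By duality $\sum_gG(g)^2<\infty$, a contradiction. Self-similar measures are of pure type, so this projection is singular.

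We finish with the Baire category argument of \cite{NPS,SV}. A projection is singular if and only if, for every $n$, it gives mass greater than $1-1/n$ to an open set of length less than $1/n$. So the singular directions form a $G_\delta$ set. By Lemma \ref{lgreen} this set contains a dense subset of a non-empty perfect set, and it is therefore uncountable.
\end{proof}

\end{document}
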